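# Periodic Orbits of Gross–Pitaevskii in the Whole Plane with Rigidly Rotating Vortices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct time-periodic solutions of the Gross–Pitaevskii equation on $\mathbb R^2$, with modulus tending to one at infinity, whose vortices rotate rigidly for all time. They exist for every sufficiently small $\varepsilon>0$. They follow a class of symmetric relative equilibria of the point vortex system that includes the co-rotating pair and all regular polygons. The solutions carry a standing sound wave, whose leading strength we compute. The proof combines a rotational ansatz and a degree argument with a flux that is almost conserved in the radial variable.

## 1 Introduction

We consider the Gross–Pitaevskii (GP) equation on the whole plane,
$$iu_t+\Delta u+\frac1{\varepsilon^2}(1-|u|^2)u=0,\qquad (x,t)\in\mathbb R^2\times\mathbb R,\tag{1.1}$$
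with the condition
$$u(re^{i\theta},t)-e^{iN\theta}\to0\qquad\text{as }r\to\infty .\tag{1.2}$$
Here $N$ is an integer and $\varepsilon>0$ is small but fixed. The equation models a superfluid, and the zeros of $u$ are its vortices.

As $\varepsilon\to0$ the vortices move according to the point vortex system [CJ, LX]. Quantitative estimates were proved in [JS], the plane with $N\ne0$ was treated in [BJS], and precise asymptotics were obtained in [DJM]. For fixed $\varepsilon$ these results hold on bounded time intervals. The known planar solutions that keep their vortex structure for all time are stationary, as in [CLWY], or travelling, as in [BS, LW, GLQW]. Rotating solutions were found by Gelantalis and Sternberg on the sphere [GS] and by Venkatraman in the disc [V].

This leaves open the simplest periodic motion of all. Can two equal vortices in the plane circle each other forever? The obstacle is sound. A frame turning with unit angular velocity moves faster than the sound speed $\sqrt2/\varepsilon$ outside a large circle. The formal analysis of Ovchinnikov and Sigal [OS] accordingly predicts that a pair radiates and drifts apart. To our knowledge, no solution of (1.1)–(1.2) with rotating vortices was previously known.

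We show that such solutions exist. The emitted wave is balanced by an incoming one, and the resulting standing wave decays at infinity. The following statement summarizes Theorems 4.1 and 4.2. Assumption A is stated in Section 2.

**Theorem 1.1.** *Let $(b_\alpha,d_\alpha)$ be a relative equilibrium with angular velocity one that satisfies Assumption A, and let $N=\sum d_\alpha$. There are $\varepsilon_0,C>0$ such that, for every $0<\varepsilon<\varepsilon_0$, problem (1.1)–(1.2) has a smooth time-periodic solution $u_\varepsilon(x,t)=e^{iNt}u_\varepsilon(e^{-it}x,0)$ with the following properties.*

1. *At every time $t$, it has exactly one zero in each disc $|x-e^{it}b_\alpha|\le C\varepsilon$. This zero has degree $d_\alpha$, and there are no other zeros.*
2. *For $|x|\ge1/\varepsilon$, $\ |u_\varepsilon-e^{iN\theta}|\le C\varepsilon^{3/2}|x|^{-1/2}\sqrt{\log(|x|/\varepsilon)}$.*
3. *With $q=\sum d_\alpha b_\alpha^2\in\mathbb R$, and with $o(1)\to0$ as $\varepsilon\to0$,*
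$$\lim_{\rho\to\infty}\frac1\rho\int_{|x|<\rho}|\partial_ru_\varepsilon|^2\,dx=\Big(\frac{\sqrt2\,\pi^2}{16}\,q^2+o(1)\Big)\varepsilon^5 .$$

For the pair, $b=\pm1$ and $q=2$. Its standing wave therefore does not vanish, and the exponent $1/2$ in item 2 is sharp.

We now describe the rotational framework, which is taken from [V]. Put $\omega=\varepsilon^2$ and $u(x,t)=e^{iNt}v(e^{-it}x/\varepsilon)$. Then (1.1) becomes
$$S(v):=\Delta v-i\omega(\partial_\theta-iN)v+(1-|v|^2)v=0\quad\text{in }\mathbb R^2.\tag{1.3}$$
As in [V], we work in a symmetry class and use a degree argument to pass from a critical point of a modified renormalized energy to a solution. In the disc this is done by linking along a gradient flow. In the plane the energy is infinite and every nonzero angular mode oscillates at large distances, so we use the Leray–Schauder degree instead.

The main difficulty is that the waves decay only like $r^{-1/2}$. At this rate the quadratic nonlinearity is not a short-range perturbation. We therefore combine two estimates. A linear estimate gains regularity in $\theta$ but gives no decay. A nonlinear flux identity gives decay, provided that this regularity is known.

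Several ingredients have precedents. The reduction near the vortices is in the spirit of [DKM]. The flux is a nonlinear version of Kato's functional for the Helmholtz equation [K], with the radius treated as time as in spatial dynamics [Ki]. Standing waves have been used to model binary black holes [BD] and to construct weakly localized breathers [S].

Section 2 discusses relative equilibria. Section 3 studies an approximate solution and its linearization, and Section 4 proves the main theorems. Appendix A contains the technical lemmas.

**Notation.** We identify $\mathbb R^2$ with $\mathbb C$ and write $x^\perp=ix$, $(z,w)=\operatorname{Re}(\bar zw)$, and $w=w_1+iw_2$. The dot product of complex vectors is bilinear. The bracket $\langle\cdot,\cdot\rangle$ is the real $L^2$ product, on the plane or on a circle. The symbol $\|\cdot\|$ without a subscript is the $L^2(d\theta)$ norm at fixed $r=|x|$. We set
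$$R=\omega^{-1/2},\qquad \ell=\log(1/\omega),\qquad s=\omega r,\qquad r_*=R^{3/2}.$$
The cutoff $\chi$ is smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Constants $c,C$ depend only on the relative equilibrium, and $\omega$ is always sufficiently small.

## 2 Renormalized Energy and Relative Equilibria in the Plane

Consider at least two distinct points $b_\alpha$, with degrees $d_\alpha=\pm1$. The point vortex system is
$$\dot b_\alpha=2\sum_{\alpha'\ne\alpha}d_{\alpha'}\frac{(b_\alpha-b_{\alpha'})^\perp}{|b_\alpha-b_{\alpha'}|^2}.$$
It has the solution $e^{it}b_\alpha$ exactly when $b$ is a critical point of the modified renormalized energy
$$\mathcal W(b)=-\sum_{\alpha\ne\alpha'}d_\alpha d_{\alpha'}\log|b_\alpha-b_{\alpha'}|+\frac12\sum_\alpha d_\alpha|b_\alpha|^2 .$$
Any nonzero angular velocity can be normalized to one by a dilation and, if necessary, a reversal of all degrees.

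Let $\mathcal D_n$ be the group generated by $x\mapsto e^{2\pi i/n}x$ and $x\mapsto\bar x$.

**Assumption A.** *For some $n\ge2$, the configuration $(b_\alpha,d_\alpha)$ is invariant under $\mathcal D_n$, and each $b_\alpha$ is fixed by some reflection in $\mathcal D_n$. The restriction $\mathbb H$ of $D^2\mathcal W(b)$ to the space $\mathcal X$ of $\mathcal D_n$-invariant displacements is nondegenerate.*

Here are some examples.

1. The regular $n$-gon of $+1$ vortices with radius $\sqrt{n-1}$, for any $n\ge2$. As a function of the radius $t$, $\mathcal W=-n(n-1)\log t+nt^2/2+\text{const}$.
2. The same polygon with a central vortex of degree $d_0$, if $n-1+2d_0>0$. The squared radius is then $n-1+2d_0$.
3. The tripole, with degree $+1$ at $0$ and degree $-1$ at $\pm1$. Here $\mathcal W=2\log t-t^2+\text{const}$.
4. Any number of $+1$ vortices at $\sqrt2$ times the zeros of a Hermite polynomial. Here $n=2$, and $\mathcal W$ is strictly convex on ordered real configurations.

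We call $v$ *$N$-symmetric* if $v(e^{2\pi i/n}x)=e^{2\pi iN/n}v(x)$ and $v(\bar x)=\overline{v(x)}$. The operator $S$ preserves this class. A quotient of two such functions is $0$-symmetric, so its imaginary part is odd under every reflection in $\mathcal D_n$.

## 3 An Approximate Solution and Its Linearization

### 3.1 The approximate solution

Let $U=|U|e^{i\theta}$ be the degree-one solution of $\Delta U+(1-|U|^2)U=0$. Its only zero is nondegenerate. It satisfies $1-|U|^2\asymp(1+r)^{-2}$ and
$$|\nabla^kU|+(1+r)^2|\nabla^k(1-|U|^2)|\le C_k(1+r)^{-k};$$
see [HH]. We use the following theorem of del Pino, Felmer and Kowalczyk [DFK]. On the space where $\int|\nabla\psi|^2+(1-|U|^2)|\psi|^2+(U,\psi)^2<\infty$, we have
$$\mathcal Q_U(\psi):=\int|\nabla\psi|^2-(1-|U|^2)|\psi|^2+2(U,\psi)^2\ge0,\tag{3.1}$$
with equality only if $\psi=\eta\cdot\nabla U$ for some $\eta\in\mathbb R^2$.

For $\zeta\in\mathcal X$ with $|\zeta|\le\ell$, put $a_\alpha=Rb_\alpha+\zeta_\alpha$. Let $U_\alpha$ be $U(x-a_\alpha)$ if $d_\alpha=1$, and its conjugate if $d_\alpha=-1$. Define
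$$V_0=\prod_\alpha U_\alpha,\qquad P_\alpha=V_0/U_\alpha,\qquad\delta(x)=1+\min_\alpha|x-a_\alpha| .$$
The error in the point vortex law is
$$\mathbf c_\alpha:=2\nabla\arg P_\alpha(a_\alpha)-\omega a_\alpha^\perp=-d_\alpha R^{-1}\big(\nabla_\alpha\mathcal W(a/R)\big)^\perp=O(\omega\ell).\tag{3.2}$$

Fix $R_1=C_0R$ so that $|a_\alpha|\le R_1/2$. By symmetry, for $r\ge R_1$,
$$\arg V_0=N\theta+\sum_{j=n,2n,\dots}\frac{A_j}{j}\,r^{-j}\sin j\theta,\qquad A_j=\sum_\alpha d_\alpha a_\alpha^j\in\mathbb R .$$
We turn the first multipole into a standing wave. With $k_*=n\omega/\sqrt2$ and the Bessel function $Y_n$, set
$$\beta(r)=-\frac{\pi(k_*/2)^n}{(n-1)!}Y_n(k_*r),\qquad \phi=\big(1-\chi(r/R_1)\big)\chi(s/R)\frac{A_n}{n}\big(\beta(r)-r^{-n}\big)\sin n\theta .$$
We then correct the modulus. With $V_1=V_0e^{i\phi}$, define
$$h=\frac12\prod_\alpha\big(1-\chi(|x-a_\alpha|/\ell)\big)\operatorname{Re}\frac{S(V_1)}{V_1},\qquad V=V_1e^h .$$
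The function $V$ is $N$-symmetric and depends smoothly on $\zeta$. Write $E=S(V)/V$ and $B=2\nabla\log V-2iN\nabla\theta$.

**Lemma 3.1.** *(a) For $r\le R_1$,*
$$S(V)=i\sum_\alpha 1_{\{|x-a_\alpha|\le\ell\}}P_\alpha\,\mathbf c_\alpha\cdot\nabla U_\alpha+S',$$
*where $|S'|\le C\omega(\delta^{-2}+1_{\{\delta\le3\ell\}})$ and $|(iV,S')|\le C\omega\delta^{-2}$.*

*(b) For $r\ge R_1$, $\ |E|\le Cr^{-4}+C\omega^{11/4}(s+R)^{-2}$.*

*(c) For $r\ge r_*$, $\ |B|+|1-|V|^2|+\omega^{-1}|E|\le \dfrac{C\omega^{1/4}}{r(1+s)}$.*

*(d) We have $|V-V_0|\le C\omega$ everywhere, $|\nabla V|^2+|1-|V|^2|\le C\delta^{-2}$ for $s\le1$, and $|V-e^{iN\theta}|\le C\omega s^{-1/2}$ for $s\ge1$.*

*The bounds (b) and (c) also hold for $\theta$-derivatives, with $B$ written in polar components.*

The proof is in Appendix A. We have $S(V+\Psi)=S(V)+L\Psi-\mathcal N(\Psi)$, where
$$L\Psi=\Delta\Psi-i\omega(\partial_\theta-iN)\Psi+(1-|V|^2)\Psi-2(V,\Psi)V,$$
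$$\mathcal N(\Psi)=2(V,\Psi)\Psi+|\Psi|^2(V+\Psi).$$
Away from the zeros of $V$,
$$V^{-1}L(Vw)=\Delta w+(2\nabla\log V-i\omega x^\perp)\cdot\nabla w-2|V|^2w_1+Ew,\tag{3.3}$$
$$V^{-1}\mathcal N(Vw)=|V|^2\mathcal N_0(w),\qquad \mathcal N_0(w)=2w_1w+|w|^2(1+w).$$
Note that $\mathcal N_0$ is the gradient of $\mathcal P(w)=w_1|w|^2+|w|^4/4$.

### 3.2 The subsonic region

Let $D=\{r<1/\omega\}$. Define
$$\|\psi\|_H^2=\int_D|\nabla\psi|^2+\frac{|\psi|^2}{\delta^2}+(V,\psi)^2,\qquad |F|_*=|F|+\delta\,|(iV,F)| ,$$
and let $\|F\|_*$ be the $L^2(D)$ norm of $|F|_*$. Then $|\langle F,\psi\rangle|\le C\|F\|_*\|\psi\|_H$. The translation modes are
$$Z^\rho_\eta=\sum_\alpha\chi(|x-a_\alpha|/\rho)\,P_\alpha\,\eta_\alpha\cdot\nabla U_\alpha,\qquad\eta\in\mathcal X .$$
For $\sigma>0$ we use the weight $m=\exp\big(\sigma(1-\chi(r/R_1))\log(r/R_1)\big)$ and the norm
$$\|\psi\|_X=\|m\psi\|_H+\|\nabla^2(m\psi)\|_{L^2(D)} .$$
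Averages over unit balls of a function in $H^1_0(D)$ are bounded by $C\sqrt\ell$ times its Dirichlet norm. Sobolev's inequality therefore gives
$$\sup_D m|\psi|\le C\sqrt\ell\,\|\psi\|_X\qquad\text{for }\psi\in H^2\cap H^1_0(D).\tag{3.4}$$

**Proposition 3.2.** *There is $\sigma\in(0,1/20]$ with the following property. For each $N$-symmetric $F\in L^2(D)$, there are a unique $N$-symmetric $\psi\in H^2\cap H^1_0(D)$ and a unique $\gamma\in\mathcal X$ such that*
$$L\psi=F+Z^1_\gamma,\qquad\langle\psi,Z^1_\eta\rangle=0\quad\text{for all }\eta\in\mathcal X.$$
*Moreover $\|\psi\|_X\le C\|mF\|_*$.*

*Proof.* Let $\mathcal Q(\psi)=-\langle L\psi,\psi\rangle$.

*Step 1: away from the cores.* Let $\psi=Vw\in H^1_0(D)$ be $N$-symmetric and vanish within distance $\rho$ of each $a_\alpha$. Put $G=2\nabla\arg V-\omega x^\perp$, so that $\operatorname{div}(|V|^2G)=2|V|^2E_2$. By (3.3),
$$\mathcal Q(\psi)=\int|V|^2\big(|\nabla w|^2+2|V|^2w_1^2+2w_1G\cdot\nabla w_2+2E_2w_1w_2-E_1|w|^2\big).$$
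The function $w_2$ has mean zero on circles centered at the origin. By Assumption A, it also has mean zero on circles of radius at most $cR$ centered at any $a_\alpha$. Wirtinger's inequality gives $\int\delta^{-2}w_2^2\le C\int|\nabla w_2|^2$.

For $\rho$ large we have $|G|\le1.1$ and $|V|^2\ge0.9$ on the support of $w$. Lemma 3.1 gives $\delta^2|E|\le C\omega\ell^2$ there. Hence $\mathcal Q(\psi)\ge c\|\psi\|_H^2$, with $c$ independent of $\rho$.

*Step 2: coercivity.* We claim that $\mathcal Q(\psi)\ge c\|\psi\|_H^2$ for all $N$-symmetric $\psi\in H^1_0(D)$ orthogonal to the $Z^1_\eta$. Otherwise there is a sequence with $\omega\to0$, $\|\psi\|_H=1$ and $\limsup\mathcal Q(\psi)\le0$. Along a subsequence, $(\psi/P_\alpha)(a_\alpha+\cdot)$ converges weakly in $H^1_{\rm loc}$ to some $\psi_\alpha$ in the space of (3.1).

Take symmetric cutoffs with $\chi_a^2+\chi_b^2=1$ and gradients $O(1/\rho)$. Let $\chi_a$ equal one within distance $\rho$ of the vortices and vanish beyond distance $2\rho$. Then
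$$\mathcal Q(\psi)=\mathcal Q(\chi_a\psi)+\mathcal Q(\chi_b\psi)-\int(|\nabla\chi_a|^2+|\nabla\chi_b|^2)|\psi|^2.\tag{3.5}$$
The second term is nonnegative by Step 1. Let $\omega\to0$ and then $\rho\to\infty$. We obtain $\sum\mathcal Q_{U_\alpha}(\psi_\alpha)\le0$, with the vortices centered at the origin. Thus $\psi_\alpha=\eta_\alpha\cdot\nabla U_\alpha$ by (3.1). Symmetry gives $\eta\in\mathcal X$, and orthogonality gives $\eta=0$.

For fixed $\rho$ it follows that $\psi\to0$ in $L^2$ on the support of $\chi_a$. Then (3.5) and Step 1 give $\|\psi\|_H\to0$, a contradiction.

*Step 3: the estimate.* The Lax–Milgram theorem now gives $(\psi,\gamma)$. Since $m=1$ near the vortices,
$$\mathcal Q(m\psi)=-\langle mF,m\psi\rangle+\int|\nabla m|^2|\psi|^2,\qquad|\nabla m|\le C\sigma m/\delta .$$
For small $\sigma$ this yields $\|m\psi\|_H\le C\|mF\|_*$. Pairing the equation with $Z^1_\gamma$ bounds $|\gamma|$ in the same way. Since $\omega r\le1$ in $D$, the equation then bounds $\Delta(m\psi)$ in $L^2$. Finally, $\|\nabla^2(m\psi)\|_{L^2}\le\|\Delta(m\psi)\|_{L^2}$ because $D$ is convex. $\square$

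### 3.3 The wave region

For $j\in\mathbb Z$, define $k_j,\kappa_j\ge0$ by
$$k_j^2=\sqrt{1+\omega^2j^2}-1,\qquad\kappa_j^2=k_j^2+2 .$$
Then $k_j\kappa_j=\omega|j|$ and $k_j\asymp\min(\omega|j|,\sqrt{\omega|j|})$. Let $K$ and $\Lambda$ be the Fourier multipliers in $\theta$ with symbols $k_j$ and $\kappa_j$.

On each circle, the $0$-symmetric functions have a real orthonormal basis consisting of $e_0^*=(2\pi)^{-1/2}$ and
$$e_j=\frac{k_j\cos j\theta+i\kappa_j\sin j\theta}{\sqrt{\pi(k_j^2+\kappa_j^2)}},\qquad e_j^*=\frac{\kappa_j\cos j\theta-ik_j\sin j\theta}{\sqrt{\pi(k_j^2+\kappa_j^2)}},\qquad j=n,2n,\dots$$
The operator $\xi\mapsto-i\omega\xi_\theta-2\xi_1$ has eigenvalue $k_j^2$ on $e_j$ and eigenvalue $-\kappa_j^2$ on $e_j^*$. We write $\xi=\xi^y+\xi^p$, with oscillatory part $\xi^y=\sum y_je_j$ and evanescent part $\xi^p=\sum p_je_j^*$.

We measure $\xi$ on each circle by
$$\mathsf A[\xi]^2=\sum_j\Big(y_j'^2+\big(k_j^2+\tfrac{j^2}{r^2}\big)y_j^2\Big)+\sum_j\Big(p_j'^2+\big(\kappa_j^2+\tfrac{j^2}{r^2}\big)p_j^2\Big),$$
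$$\mathsf B[\xi]^2=\mathsf A[\xi^p]^2+\sum_j\tfrac{j^2}{r^2}y_j^2 .$$
We drop the argument when it is $\xi$. Clearly $\mathsf B\le\mathsf A$, and
$$\|\nabla\xi\|+\|\Lambda\xi_1\|+\|K\xi\|+\omega\|\xi\|\le C\mathsf A,\qquad\|\xi\|+\|\xi_\theta\|\le Cr\mathsf B.\tag{3.6}$$

By (3.3),
$$V^{-1}L(V\xi)=\Delta\xi-i\omega\xi_\theta-2\xi_1+\frac{2iN}{r^2}\xi_\theta+\mathcal R_1\xi,\qquad\mathcal R_1\xi=B\cdot\nabla\xi+2(1-|V|^2)\xi_1+E\xi .$$
We write the right side as $\mathcal L\xi+\mathcal R\xi$, with $\mathcal R=\mathcal R_0+\mathcal R_1$. Here $\mathcal R_0$ is $2iNr^{-2}\partial_\theta$ with its diagonal entries on the $e_j$ removed. Then $\mathcal L$ is diagonal and acts by
$$y_j\mapsto y_j''+\frac{y_j'}r+\Big(k_j^2-\frac{\nu_j^2}{r^2}\Big)y_j,\qquad p_j\mapsto p_j''+\frac{p_j'}r-\Big(\kappa_j^2+\frac{j^2}{r^2}\Big)p_j,$$
where
$$\nu_j^2=j^2+\frac{4Njk_j\kappa_j}{k_j^2+\kappa_j^2}=j^2(1+O(\omega)).$$
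For $r\ge r_*$, Lemma 3.1(c) and (3.6) give
$$\|\mathcal R_0\xi\|\le\frac Cr\mathsf B,\qquad\|(\mathcal R_0\xi)^y\|\le\frac Cr\mathsf A[\xi^p],\qquad\|\mathcal R_1\xi\|\le\frac{C\omega^{1/4}}{r(1+s)}\mathsf A .\tag{3.7}$$
These bounds remain true with $\Lambda$ applied to $\mathcal R_i\xi$ on the left and to $\xi$ on the right. Indeed, $\mathcal R_0$ commutes with $\Lambda$, and $\kappa_{i+j}\le C\kappa_i\kappa_j$.

For sources $f$ supported in $r\ge r_*$, put $\varpi(s)=s^{1/4}/(1+s)$ and
$$\|f\|_y^2=\int s^{-1/4}\|\Lambda f^y\|^2\,r\,dr,\qquad\|f\|_p=\sup_{r\ge r_*}\frac1{\varpi(s)}\Big(\int_r^{r+1}\|\Lambda f^p\|^2\Big)^{1/2}.$$

**Proposition 3.3.** *There is a linear map $f\mapsto\xi=\mathcal Gf$, acting mode by mode on compactly supported $0$-symmetric sources, such that $\mathcal L\xi=f$ and, for $r\ge r_*$,*
$$\mathsf A[\Lambda\xi^y]\le Cs^{1/8}\sqrt{\log r}\,\|f\|_y,\qquad\mathsf A[\Lambda\xi^p]\le C\varpi(s)\|f\|_p .$$

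*Proof.* Apply Lemmas A.1 and A.2 to each mode, multiply by $\kappa_j$, and sum the squares. If $r>\nu_j/k_j$, then $k_j^2\le\omega j\le\nu_j$ gives $\nu_j\le r^2$. Hence the factor $\log\nu_j$ in Lemma A.1 is at most $2\log r$. $\square$

Let $|\xi|_w$ be the sum of the absolute values of the Fourier coefficients of $\xi$ on the circle of radius $r$.

**Lemma 3.4.** *For $r\ge r_*$ we have $|\xi|_w\le C\omega^{-1}\sqrt{\log r}\,\mathsf A$. If $|\xi|_w\le\omega$, then*
$$\|\Lambda\mathcal N_0(\xi)^y\|+\omega\|\Lambda\mathcal N_0(\xi)\|\le C|\xi|_w\mathsf A,\qquad\int\big(|\xi_1||\xi|^2+|\xi|^4\big)d\theta\le C\omega^{-1}|\xi|_w\mathsf A^2 .$$
*The quadratic and cubic parts of $\mathcal N_0$ satisfy the same bounds separately.*

*Proof.* The first bound is of Brezis–Gallouët type [BG]. It follows from Cauchy–Schwarz and
$$\sum_{j\ge1}\big(k_j^2+j^2/r^2\big)^{-1}\le C\omega^{-2}\log r,$$
which one sees by splitting the sum at $j=1/\omega$ and $j=r^2$.

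Since $k_{i+j}\le C(k_i+k_j)$, Young's inequality gives $\|K\mathcal N_0\|\le C|\xi|_w\mathsf A$. By (3.6),
$$\|\mathcal N_0\|\le C\omega^{-1}|\xi|_w\mathsf A,\qquad\|\operatorname{Im}\mathcal N_0\|\le C|\xi|_w\big(\|\xi_1\|+|\xi|_w\|\xi\|\big)\le C|\xi|_w\mathsf A .$$
Now use $\Lambda^2=K^2+2$ and $\|\Lambda f^y\|\le C(\|Kf_1\|+\|\Lambda f_2\|)$. The integral is bounded directly by (3.6). $\square$

The next lemma is the flux identity. Put $z=\sqrt r\,\xi$. Then $\sqrt r\,\mathcal L\xi=z''+\mathsf Q(r)z$, where $\mathsf Q$ is diagonal with entries
$$k_j^2-\frac{\nu_j^2-1/4}{r^2}\qquad\text{and}\qquad-\kappa_j^2-\frac{j^2-1/4}{r^2}.$$

**Lemma 3.5.** *On an interval contained in $\{s\ge1\}$, suppose that $|\xi|_w\le\omega$ and*
$$\mathcal L\xi=\vartheta(r)\,\Pi\big(|V|^2\mathcal N_0(\xi)-\mathcal R\xi-E\big).$$
*Here $0\le\vartheta\le1$ and $|\vartheta'|\le C/r$. Either $\Pi$ is the projection onto finitely many angular modes and $\Pi\xi=\xi$, or $\Pi$ is the identity and $\xi$ is smooth. Then*
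$$\mathcal H(r)=\|z'\|^2+\langle\mathsf Qz,z\rangle-2r\vartheta\int\mathcal P(\xi)\,d\theta$$
*satisfies*
$$|\mathcal H-r\mathsf A^2|\le Cr\big(\mathsf A\mathsf B+\omega^{-1}|\xi|_w\mathsf A^2\big),\tag{3.8}$$
$$|\mathcal H'|\le C\big(\mathsf A\mathsf B+\omega^{-1}|\xi|_w\mathsf A^2+\omega^{1/4}s^{-1}\mathsf A^2+r\|E\|\mathsf A\big).\tag{3.9}$$

*Proof.* Inequality (3.8) follows from the definitions, (3.6) and Lemma 3.4.

Put $g=(|V|^2-1)\mathcal N_0(\xi)-\mathcal R\xi-E$. We differentiate $\mathcal H$, using $2\sqrt r\,z'=2r\xi'+\xi$ and $\mathcal N_0=\nabla\mathcal P$. The terms $2r\vartheta\langle\mathcal N_0(\xi),\xi'\rangle$ cancel, and there remains
$$\mathcal H'=\langle\mathsf Q'z,z\rangle+\vartheta\langle\mathcal N_0(\xi),\xi\rangle-2(r\vartheta)'\int\mathcal P(\xi)\,d\theta+\vartheta\langle g,2r\xi'+\xi\rangle .$$
The first term is $O(\mathsf B^2)$. The next two are bounded by Lemma 3.4, because $(\mathcal N_0(\xi),\xi)=3\xi_1|\xi|^2+|\xi|^4$. For the last term, (3.7) and Lemmas 3.1(c) and 3.4 give
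$$r\|g\|\le C\big(\mathsf B+\omega^{1/4}s^{-1}\mathsf A+r\|E\|\big).\tag{3.10}$$
This proves (3.9). $\square$

## 4 Periodic Solutions to Gross–Pitaevskii via Degree Theory

**Sketch of the argument.** We split the correction to $V$ into a part $\psi$ in the subsonic disc and a part $\xi$ in the wave region. The problem for $\xi$ is first truncated in radius and in frequency.

Proposition 3.3 allows $\mathsf A$ to grow, but it shows that $\mathsf B$ decays faster than $r^{-1/2}$. This makes the errors in Lemma 3.5 small, so $\mathsf A$ decays almost like $r^{-1/2}$. That decay in turn bounds the nonlinear source. The resulting estimates do not depend on the truncation, and they yield a fixed point by degree theory.

Fix $\sigma$ as in Proposition 3.2, and put $\mu=\omega^{\sigma/12}$. Then $\omega^{1/40}\le\mu^6$, and $m\asymp\mu^{-6}$ where $s\asymp1$.

**Theorem 4.1.** *Under Assumption A, for every sufficiently small $\omega>0$ there are $\zeta\in\mathcal X$ with $|\zeta|\le C$ and a smooth $N$-symmetric solution $v$ of (1.3) with*
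$$\sup|v-V_0|\le C\omega\ell^4.$$
*It has exactly one zero within distance one of each $a_\alpha$, of degree $d_\alpha$, and no other zeros. For $s\ge1$, the function $\xi=v/V-1$ satisfies*
$$\mathsf A\le\omega^2\min\big(Cs^{-1/2},\,\mu^3s^{-9/20}\big),\qquad\mathsf B\le\omega^2s^{-3/4}.\tag{4.1}$$

*Proof.* **Step 1: a fixed point problem.** Let $\chi_1=\chi(4s)$ and $\chi_*=1-\chi(r/r_*)$. We look for
$$v=V+\chi_1\psi+\Xi,\qquad\Xi=V\chi_*\xi .$$
Define $F_1$ in $D$ by
$$F_1=-[\Delta,\chi_*](V\xi)+\int_0^1D\mathcal N(\Xi+t\chi_1\psi)\psi\,dt.$$
Define $F_2$ on $r\ge r_*$, and extend it by zero, by
$$F_2=|V|^2\chi_*^{-1}\mathcal N_0(\chi_*\xi)-\mathcal R\xi-(1-\chi_1)E-V^{-1}[\Delta,\chi_1]\psi .$$
The expression $\chi_*^{-1}\mathcal N_0(\chi_*\xi)$ is a polynomial in $\chi_*$, so it is defined where $\chi_*=0$. Expanding $S(v)$ shows that $S(v)=0$ as soon as
$$L\psi=-S(V)+F_1\ \text{ in }D,\qquad\mathcal L\xi=F_2\ \text{ for }r>r_*.\tag{4.2}$$

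Let $J>1/\omega$, and let $\Pi_J$ be the projection onto angular modes $j\le J$. We work in the Banach space of triples $X=(\psi,f,\zeta)$ of the following kind:

- $\psi\in H^2\cap H^1_0(D)$ is $N$-symmetric;
- $f=\Pi_Jf\in L^2$ is $0$-symmetric and supported in $r_*\le r\le2J$;
- $\zeta\in\mathcal X$.

We always take $\xi=\mathcal Gf$. Let $\mathcal O$ be the bounded open neighborhood of $0$ given by
$$\|\psi\|_X<\omega\ell^3,\qquad\|f\|_y<\omega^2\mu^4,\qquad\|f\|_p<\omega^2\mu^5,\qquad|\zeta|<\ell .$$
Put $\widetilde Z_\eta=Z_\eta^{\ell^5}$, and define $\Gamma\in\mathcal X$ by
$$\Gamma\cdot\eta=\langle S(V)-F_1,\widetilde Z_\eta\rangle+\langle\psi,L\widetilde Z_\eta\rangle .$$
On $\overline{\mathcal O}$ define $\mathcal TX=(\hat\psi,\hat f,\hat\zeta)$. Here $\hat\psi$ is given by Proposition 3.2 with $F=-S(V)+F_1$, and
$$\hat f=\chi(r/J)\,\Pi_JF_2,\qquad\hat\zeta=\zeta-(\pi\omega\mathbb H)^{-1}\Gamma .$$

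The map $\mathcal T$ is continuous. It is also compact. Indeed, $\psi$ and $\xi$ are bounded in $H^2$ on the bounded sets involved, while $F_1$ and $F_2$ contain at most first derivatives.

Suppose that $X\in\overline{\mathcal O}$ and $X=\lambda\mathcal TX$ for some $\lambda\in[0,1]$. In Steps 2 to 5 we show that $X\in\mathcal O$. No constant below depends on $J$.

**Step 2: decay in the wave region.** By Proposition 3.3,
$$\mathsf A[\Lambda\xi]\le C\omega^2\mu^4s^{1/8}\sqrt{\log r},\qquad\mathsf A[\Lambda\xi^p]\le C\omega^2\mu^5\varpi(s).\tag{4.3}$$
Since $j/r=k_j\kappa_j/s$, it follows that
$$\mathsf B\le C\omega^2\mu^4\sqrt\ell\,s^{-3/4}\qquad(s\ge1).\tag{4.4}$$

**Claim.** *For $s\ge1$ we have $\mathsf A\le\omega^2\mu^3s^{-9/20}$.*

By (4.3), this holds strictly at $s=1$. On any interval $[1/\omega,r]$ where it holds, Lemma 3.4 gives
$$|\xi|_w\le C\omega\mu^3\sqrt\ell\,s^{-2/5}\le\omega .$$
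Thus Lemma 3.5 applies there with $\vartheta=\lambda\chi(r/J)$.

The first three terms in (3.9) are bounded by $C\omega^4\mu^7\sqrt\ell\,s^{-6/5}$. The right side of (3.8) is at most $C\omega^3\mu^7\sqrt\ell$. At $s=1$ we have $r\mathsf A^2\le C\omega^3\mu^8\ell$. Integrating (3.9), with $dr=ds/\omega$, we obtain
$$r\mathsf A(r)^2\le C\omega^3\mu^7\ell+C\int_{1/\omega}^rt\,\|E(t)\|\,\mathsf A(t)\,dt.\tag{4.5}$$
For $s\ge1/4$, Lemma 3.1(b) reads $|E|\le C\omega^{11/4}(s+R)^{-2}$. The last integral is therefore at most
$$C\mu^3\omega^{11/4}s^{1/10}\int_1^\infty\frac{t^{9/20}\,dt}{(t+R)^2}\le C\mu^3\omega^{3+1/40}s^{1/10}\le C\omega^3\mu^9s^{1/10}.$$
Hence $\mathsf A\le C\omega^2\mu^{7/2}\sqrt\ell\,s^{-9/20}$. This improves the assumed bound, so the Claim follows by continuity.

We also have $\int_{1/\omega}^\infty\sqrt t\,\|E\|\,dt\le C\omega^{3/2}$. Taking the supremum of $\sqrt r\,\mathsf A$ over a bounded interval in (4.5) gives
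$$\mathsf A\le C\omega^2s^{-1/2}\qquad(s\ge1).\tag{4.6}$$

**Step 3: the outer source.** By (4.3) and the Claim,
$$\mathsf A\le\omega^2\mu^3\min(s^{1/8},s^{-9/20})\quad\text{and}\quad|\xi|_w\le\omega\qquad\text{for all }r\ge r_*.$$
We estimate the terms of $F_2$ in turn. Note that $s\ge\omega^{1/4}$ on $r\ge r_*$.

*The nonlinear term.* Write $n_*=\chi_*^{-1}\mathcal N_0(\chi_*\xi)$. Lemma 3.4 gives
$$\|\Lambda n_*^y\|+\omega\|\Lambda n_*\|\le C\omega^3\mu^6\min(s^{1/4},s^{-9/10})\sqrt{\log r}.$$
Both norms of $n_*$ are therefore at most $C\omega^2\mu^6\sqrt\ell$. For the $y$-norm, the integrand at infinity is $s^{-21/20}\log r$.

*The terms $\mathcal R_1\xi$ and $(|V|^2-1)n_*$.* After applying $\Lambda$, both are bounded by $C\omega^{1/4}r^{-1}(1+s)^{-1}\mathsf A[\Lambda\xi]$. By (4.3), their $y$-norms are at most $C\omega^{9/4}\ell$. Their $p$-norms are at most
$$C\omega^3\sup_{r\ge r_*} s^{-9/8}(1+s)\sqrt{\log r}\le\omega^{5/2}.$$

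*The term $\mathcal R_0\xi$.* Its $p$-norm is bounded in the same way. By (3.7) and (4.3), its $y$-norm is at most
$$C\omega^2\mu^5\Big(\int_0^\infty s^{-5/4}\varpi^2\,ds\Big)^{1/2}\le C\omega^2\mu^5 .$$

*The residual.* By Lemma 3.1(b), both norms of $(1-\chi_1)E$ are at most $C\omega^{9/4}$.

*The commutator.* The function $g=V^{-1}[\Delta,\chi_1]\psi$ is supported in $1/4\le s\le1/2$. There
$$\|\Lambda g\|_{L^2}\le C\big(\|g\|_{L^2}+\omega\|g_\theta\|_{L^2}\big)\le C\omega\mu^6\|\psi\|_X .$$
Both of its norms are thus at most $C\omega^2\mu^6\ell^3$.

Altogether, $\|\hat f\|_y\le C\omega^2\mu^5$ and $\|\hat f\|_p\le C\omega^2\mu^6\ell^3$. These are strictly smaller than the bounds defining $\mathcal O$.

**Step 4: the inner source.** Lemma 3.1(a) and (b) give $\|mS(V)\|_*\le C\omega\ell^2$. The commutator in $F_1$ is supported in $r_*\le r\le2r_*$. By (3.6) and (4.3), it contributes at most
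$$C\mu^{-6}r_*\sup_{r_*\le r\le2r_*}\mathsf A\le C\mu^{-6}\omega^{5/4}$$
to $\|mF_1\|_*$.

For the other part of $F_1$, put $|\Psi|_e=|(V,\Psi)|+|\Psi|/\delta$. We have
$$(iV,\mathcal N(\Psi))=\big(2(V,\Psi)+|\Psi|^2\big)(iV,\Psi).$$
It follows that, whenever $\delta|\Psi|\le1$,
$$|D\mathcal N(\Psi)\psi|_*\le C\delta\big(|\Psi|\,|\psi|_e+|\psi|\,|\Psi|_e\big).$$
In $D$, (3.4), (4.3) and Lemma 3.4 give
$$\delta|\psi|\le C\mu^6\ell^4,\qquad\delta|\Xi|\le C\mu^4\ell,\qquad\big\||\Xi|_e\big\|_{L^2(D)}\le C\omega\mu^4\sqrt\ell .$$
For the product $\delta|\psi||\Xi|_e$ we use $\delta\le C/\omega$ and (3.4). We conclude that
$$\|mF_1\|_*\le C\omega\mu^4\ell^4\le\omega\mu^3.\tag{4.7}$$
Proposition 3.2 now gives $\|\hat\psi\|_X\le C\omega\ell^2<\omega\ell^3$.

**Step 5: the positions of the vortices.** Let $|\eta|=1$. Then $\|\widetilde Z_\eta\|_H\le C$. The function $\eta_\alpha\cdot\nabla U_\alpha$ solves the equation linearized at $U_\alpha$. Thus $L\widetilde Z_\eta$ consists of a cutoff error, of size $O(\ell^{-15})$ on annuli of radius $\ell^5$, and terms of size $O(\ell^C/R)$. Hence $\|L\widetilde Z_\eta\|_*\le C\ell^{-5}$. Together with (4.7), this gives
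$$\Gamma\cdot\eta=\langle S(V),\widetilde Z_\eta\rangle+O(\omega).$$

We have $|\widetilde Z_\eta|\le C/\delta$ and $|(V,\widetilde Z_\eta)|\le C\delta^{-3}$. So the term $S'$ of Lemma 3.1(a) contributes $O(\omega)$. For the main term we use
$$(i\mathbf c_\alpha\cdot\nabla U_\alpha,\ \eta_\alpha\cdot\nabla U_\alpha)=-(\eta_\alpha^\perp\cdot\mathbf c_\alpha)\det\nabla U_\alpha .$$
The integral of $\det\nabla U_\alpha$ over $|x-a_\alpha|\le\ell$ is $\pi d_\alpha+O(\ell^{-2})$. By (3.2),
$$\Gamma\cdot\eta=\pi R^{-1}\nabla\mathcal W(b+\zeta/R)\cdot\eta+O(\omega)=\pi\omega\,\mathbb H\zeta\cdot\eta+O(\omega).$$
Therefore $|\hat\zeta|\le C<\ell$.

**Step 6: conclusion.** We have shown that $X\ne\lambda\mathcal TX$ on $\partial\mathcal O$ for all $\lambda\in[0,1]$. The Leray–Schauder degree of $I-\mathcal T$ on $\mathcal O$ is thus one, and $\mathcal T$ has a fixed point.

At a fixed point, $|\zeta|\le C$ and $\Gamma=0$. Pairing $L\psi=-S(V)+F_1+Z^1_\gamma$ with $\widetilde Z_\gamma$ gives
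$$\langle Z^1_\gamma,\widetilde Z_\gamma\rangle=\Gamma\cdot\gamma=0.$$
Hence $\gamma=0$, and the first equation of (4.2) holds.

Now let $J\to\infty$ with $\omega$ fixed. Along a subsequence, $\zeta$ converges and $\psi$ converges weakly in $H^2(D)$. The functions $\xi$ are uniformly bounded, and they converge weakly in $H^1$ on bounded subsets of $\{r>r_*\}$. Each mode of $\xi$ converges locally in $C^1$. The limit satisfies (4.2). By Fatou's lemma it also satisfies the Claim, (4.4) and (4.6), and these give (4.1).

Thus $v$ is a bounded weak solution of (1.3), and so it is smooth. The bound on $v-V_0$ follows from (3.4), from $|\xi|\le\omega$, and from Lemma 3.1(d). By elliptic estimates, $v-V_0\to0$ in $C^1$ on unit balls about the $a_\alpha$ as $\omega\to0$. The zeros of $V_0$ are nondegenerate, and $|V_0|\ge c$ outside these balls. This proves the statement about zeros. $\square$

Our second theorem describes the solution at infinity.

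**Theorem 4.2.** *The solution of Theorem 4.1 satisfies $|v-e^{iN\theta}|\le C(\omega\log r/r)^{1/2}$ for $s\ge1$, and*
$$\lim_{\rho\to\infty}\frac1\rho\int_{r<\rho}|\partial_rv|^2\,dx=\Big(\frac{\sqrt2\,\pi^2}{16}q^2+o(1)\Big)\omega^3\qquad\text{as }\omega\to0.$$

*Proof.* The first bound follows from (4.1) and Lemmas 3.1(d) and 3.4.

For the second, let $V^\flat$ and $E^\flat$ be obtained by repeating the construction of Section 3.1 with $\phi=0$. The proof of Lemma 3.1 shows that (c) still holds and that $|E^\flat|\le C\omega^3s^{-2}$ for $s\ge1$. Put $\xi^\flat=v/V^\flat-1$, and let $\mathsf A^\flat,\mathsf B^\flat,\mathcal H^\flat,z^\flat$ be the associated quantities.

Write $\phi=\varphi(r)\sin n\theta$. For $s\ge1$ we have $|\varphi|+\omega^{-1}|\varphi'|\le C\omega s^{-1/2}$. In the notation of Appendix A,
$$\Upsilon:=\log(V/V^\flat)=i\phi+\frac\omega2\phi_\theta+\mathcal O(\omega^3/s),$$
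and $\Upsilon=0$ for $s\ge2R$. Also $k_n/\kappa_n=n\omega/2+O(\omega^3)$. Since $\xi^\flat=\xi+(e^\Upsilon-1)(1+\xi)$, it follows from (3.6) and (4.1) that
$$\xi^\flat=\xi+\sqrt\pi\,\varphi\,e_n+\xi^{\rm rem},\qquad\mathsf A[\xi^{\rm rem}]\le C\omega^2/s.\tag{4.8}$$
Consequently $\mathsf A^\flat\le C\omega^2s^{-1/2}$ and $\mathsf B^\flat\le C\omega^2s^{-3/4}$.

Let $s_2=\mu^{-20}\le\omega^{-1/12}$ and $r_2=s_2/\omega$. For $s\ge s_2$, Lemma 3.4 gives $|\xi^\flat|_w\le\omega$. Lemma 3.5, with $\vartheta=1$ and $\Pi$ the identity, then yields
$$|(\mathcal H^\flat)'|\le C\omega^4\sqrt\ell\,s^{-5/4}.$$
So $\mathcal H^\flat$ has a limit at infinity, and
$$\mathcal H^\flat(\infty)=r_2\,\mathsf A^\flat(r_2)^2+o(\omega^3).$$

At $r_2$, (4.1) gives $\sqrt r\,\mathsf A[\xi]\le\omega^{3/2}\mu^2$. By (4.8),
$$\mathcal H^\flat(\infty)=\pi r_2\big(\varphi'^2+k_*^2\varphi^2\big)(r_2)+o(\omega^3).$$
If $n\ge3$, then $q=0$ and the right side is $o(\omega^3)$. If $n=2$, then near $r_2$
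$$\varphi=-\frac\pi4\big(q+o(1)\big)\,\omega\,Y_2(k_*r)+\mathcal O(\omega s^{-2}).$$
Since $Y_2(t)^2+Y_2'(t)^2\sim2/(\pi t)$ as $t\to\infty$, in both cases
$$\mathcal H^\flat(\infty)=\Big(\frac{\sqrt2\,\pi^2}{8}q^2+o(1)\Big)\omega^3 .$$

Finally, fix $\omega$ and let $r\to\infty$. The equation, Lemma 3.4 and (3.10) give
$$\frac d{dr}\langle(z^\flat)',z^\flat\rangle=2\|(z^\flat)'\|^2-\mathcal H^\flat+o(1).$$
The quantity $\langle(z^\flat)',z^\flat\rangle$ is bounded, so the mean value of $\|(z^\flat)'\|^2$ is $\mathcal H^\flat(\infty)/2$. Since $r\|\partial_rv\|^2=\|(z^\flat)'\|^2+o(1)$, the result follows. $\square$

Theorem 1.1 follows from Theorems 4.1 and 4.2 on setting $\omega=\varepsilon^2$ and $u_\varepsilon(x,t)=e^{iNt}v(e^{-it}x/\varepsilon)$.

**Remark 4.3.** When $q\ne0$, the energy of our solutions in large discs grows linearly with the radius. This is consistent with the prediction of [OS] that a pair with finite renormalized energy loses energy to sound. We do not prove that rotating solutions with finite renormalized energy cannot exist, and we make no claim about stability.

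## Appendix A. Some Technical Lemmas

*Proof of Lemma 3.1.* **The region $r\le R_1$.** Here $\phi=0$. Consider the set where $a_\alpha$ is the nearest vortex, and write $P=P_\alpha$. Then
$$S(V_0)=P\,(2\nabla\log P-i\omega x^\perp)\cdot\nabla U_\alpha+V_0T,$$
$$T=\frac{\Delta P}P-i\omega\partial_\theta\log P-N\omega+|U_\alpha|^2(1-|P|^2).$$
On this set $\arg P$ is harmonic, $|\nabla^k\arg P|\le CR^{-k}$ for $k\ge1$, and $|\nabla^k\log|P||\le CR^{-2-k}$ for $k\ge0$. Hence $T_1=O(\omega)$ and $T_2=O(R^{-4})$. Moreover
$$2\nabla\log P-i\omega x^\perp=i\big(\mathbf c_\alpha+O(\omega|x-a_\alpha|)\big)+O(R^{-3}),$$
with real error terms. Since $(U_\alpha,\nabla U_\alpha)=O(\delta^{-3})$, this proves (a) for $|x-a_\alpha|\le\ell$, where $h=0$.

For $|x-a_\alpha|\ge\ell$ we have $|\mathbf c_\alpha|\le C\omega\delta$. The same formulas show that $E_0=S(V_0)/V_0$ satisfies
$$|\nabla^k\operatorname{Re}E_0|\le C\omega\delta^{-k},\qquad|\operatorname{Im}E_0|\le C\omega\delta^{-2}.$$
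Thus $|\nabla^kh|\le C\omega\delta^{-k}$, and
$$E=E_0+\Delta h+|\nabla h|^2+(2\nabla\log V_0-i\omega x^\perp)\cdot\nabla h+|V_0|^2(1-e^{2h})=E_0-2h+O(\omega\delta^{-2}).$$
Since $2h=\operatorname{Re}E_0$ for $|x-a_\alpha|\ge2\ell$, this completes (a).

**The region $r\ge R_1$.** Put
$$\mathfrak a=\omega\big(s^{-2}+s^{-1/2}1_{\{s\le2R\}}\big),\qquad\mathfrak k=r^{-1}+\omega1_{\{s\le2R\}} .$$
Write $g=\mathcal O(G)$ if $|\partial_r^i\partial_\theta^jg|\le C_{ij}\mathfrak k^iG$ for all $i,j$. Note that $\mathfrak a\le C$ and $r^{-2}\le\omega\mathfrak a\le C\mathfrak k^2\le C\omega$.

The asymptotics of $Y_n$ give $\beta=r^{-n}(1+\mathcal O(s^2))$ for $s\le1$, and $\beta=\mathcal O(\omega^ns^{-1/2})$ for $1\le s\le2R$. Hence
$$\phi=\mathcal O(\omega),\qquad\Phi:=\arg V_1-N\theta=\mathcal O(\mathfrak a).$$
Since $\sum a_\alpha=0$, the function $\log|V_0|$ is the sum of a radial term $\mathcal O(r^{-2})$ and a term $\mathcal O(R^2r^{-4})=\mathcal O(\mathfrak ar^{-2})$.

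For $\Theta=N\theta+\Phi$ and any $\varrho>0$,
$$\frac{S(\varrho e^{i\Theta})}{\varrho e^{i\Theta}}=\frac{\Delta\varrho}\varrho-|\nabla\Theta|^2+\omega\Phi_\theta+1-\varrho^2+i\big(\Delta\Phi+2\nabla\Theta\cdot\nabla\log\varrho-\omega\partial_\theta\log\varrho\big).$$
Take first $\varrho=|V_0|$. This shows that
$$h=\frac\omega2\Phi_\theta+h_0(r)+\mathcal O(\mathfrak ar^{-2}+\mathfrak a^2\mathfrak k^2),\qquad h_0=\mathcal O(r^{-2}).$$
In particular $h=\mathcal O(\omega\mathfrak a)$. Now take $\varrho=|V_0|e^h$. We obtain
$$E=i\Big(\Delta-\frac{\omega^2}2\partial_\theta^2\Big)\Phi+\mathcal O(\omega\mathfrak a\mathfrak k^2),\qquad\omega\mathfrak a\mathfrak k^2\le Cr^{-4}+C\omega^41_{\{s\le2R\}} .$$

In the first term, the multipoles $j\ge2n\ge4$ contribute $\mathcal O(\omega^2R^4r^{-4})=\mathcal O(r^{-4})$. The mode $j=n$ contributes nothing for $2R_1\le r\le R/\omega$, by Bessel's equation. It contributes $\mathcal O(\omega^2)=\mathcal O(r^{-4})$ for $r\le2R_1$. For $s\ge R$ it contributes
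$$\mathcal O\big(\omega^3s^{-2}+\omega^3s^{-3/2}1_{\{s\le2R\}}\big).$$
This proves (b).

Finally, $B=\mathcal O(\mathfrak a\mathfrak k)$ and $1-|V|^2=\mathcal O(\omega\mathfrak a)$. Checking the three ranges $\omega^{1/4}\le s\le1$, $1\le s\le2R$ and $s\ge2R$ gives (c). Part (d) follows from the bounds on $\phi$, $\Phi$ and $h$. $\square$

The next lemma solves for an oscillatory mode. We impose a Dirichlet condition at its turning point and continue outward as an initial value problem.

**Lemma A.1.** *Let $k>0$, $\nu^2\ge3.9$ and $T=\nu/k$. Suppose that $F^2=\int_0^\infty r^{-1/4}f^2\,r\,dr<\infty$. The equation*
$$y''+y'/r+(k^2-\nu^2/r^2)y=f$$
*has a solution, depending linearly on $f$, with $y(T)=0$ and*
$$|y'|+(k+\nu/r)|y|\le Cr^{1/8}F\big(1+1_{\{r>T\}}\sqrt{\log\nu}\big).$$

*Proof.* Use the variable $t=\log(r/T)$. The equation becomes
$$\ddot y+Qy=g,\qquad Q=\nu^2(e^{2t}-1),\qquad g=r^2f .$$
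Let $\tau=9/8$, so that $r^{-\tau}g$ has norm $F$ in $L^2(dt)$.

On $t<0$ put $w=r^{-\tau}y$. Then
$$-\ddot w-2\tau\dot w+(|Q|-\tau^2)w=-r^{-\tau}g .$$
Hardy's inequality gives $\int\dot w^2\ge\int w^2/(4t^2)$ on $H^1_0(-\infty,0)$. Also
$$\frac1{4t^2}+|Q|\ge\max(1.8,\ c\nu^{4/3}),\qquad\tau^2<1.3 .$$
The Lax–Milgram theorem therefore gives a solution with
$$\|\dot w\|_{L^2}+\||Q|^{1/2}w\|_{L^2}+\nu^{2/3}\|w\|_{L^2}\le C\nu^{-2/3}F .$$
In particular $\nu|w|\le CF$.

The function $e=r^{-2\tau}(\dot y^2+Qy^2)$ is integrable, and
$$\dot e=-2\tau e+\dot Qw^2+2r^{-2\tau}g\dot y,\qquad0\le\dot Q\le2\nu^2 .$$
Hence $|e|\le C\nu^{-2/3}F^2$. This proves the estimate for $r\le T$. It also gives $|\dot y|\le C\nu^{-1/3}T^\tau F$ at $t=0$.

For $t>0$ continue $y$ as a solution of the initial value problem. Put $P=\max(Q,\nu^{4/3})$ and $e=y^2+\dot y^2/P$. Since $P$ is nondecreasing,
$$\dot e\le\nu^{2/3}1_{\{Q<\nu^{4/3}\}}\,e+2|g|\sqrt{e/P}.$$
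The set $\{t>0:Q<\nu^{4/3}\}$ has length at most $\nu^{-2/3}$. Gronwall's inequality and Cauchy–Schwarz give
$$\sqrt e\le C\nu^{-1}T^\tau F+CF\Big(\int_0^t\frac{r^{2\tau}}P\,dt\Big)^{1/2}\le Ck^{-1}r^{1/8}F\big(1+\sqrt{\log\nu}\big).$$
In the last step we used $P\ge c\nu^2(t+\nu^{-2/3})$ for $r\le2T$, and $P\ge\frac34k^2r^2$ for $r\ge2T$. Since $P\le k^2r^2$ and $\nu/r\le k$ when $r\ge T$, the proof is complete. $\square$

**Lemma A.2.** *Let $\kappa^2\ge2$ and $j\ge0$, and put $g(r)^2=\kappa^2+j^2/r^2$. Let $f\in L^2$ have compact support in $(0,\infty)$. Let $p$ be the solution of $p''+p'/r-g^2p=f$ with $pe^{ij\theta}\in H^1(\mathbb R^2)$. Then for $r\ge2$,*
$$p'(r)^2+g(r)^2p(r)^2\le C\int e^{-|t-r|/2}f(t)^2\,dt .$$

*Proof.* Put $G=p'^2+g^2p^2$. Multiply the equation by $te^{-|t-r|}p(t)$ and integrate. Since $g^2\ge2$,
$$\int e^{-|t-r|}G\,t\,dt\le2\int e^{-|t-r|}g^{-2}f^2\,t\,dt .$$
We have $t\,g(t)^{-2}\le r\,g(r)^{-2}\max(1,t/r)^3$. Hence
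$$\int_{r-1}^{r+1}G\le Cg(r)^{-2}\int e^{-|t-r|/2}f^2\,dt .$$
On $[r-1,r+1]$ the equation gives $|G'|\le Cg(r)G+f^2$, and the pointwise bound follows. $\square$
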